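\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Compactness of Hecke Operators]{Elementary Schlesinger Transformations, Square-Integrable Half-Densities, and Compactness of Hecke Operators}
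\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hecke operators of the analytic Langlands correspondence average a half-density on the moduli space of bundles over all elementary Schlesinger transformations at a point of the curve. The \emph{compactness conjecture} of Etingof, Frenkel, and Kazhdan states that they are commuting compact normal operators without a common kernel. We prove this conjecture over the complex numbers for the group $PGL_m$, for every $m$ and for every curve of genus $g$ with $n$ parabolic points such that $2g-2+n>0$. The main step is to factor a degeneration of bundles into elementary Schlesinger transformations with respect to the parameter of the degeneration. It shows that Schwartz half-densities on the stack of bundles are square-integrable, as conjectured by Braverman and Kazhdan.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

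The simplest way to change a vector bundle on a curve is to choose a subspace in one of its fibres and to keep only the sections that pass through it. In the theory of linear differential equations this operation goes back to L.~Schlesinger \cite{Sch}, and it was studied systematically by M.~Jimbo and T.~Miwa \cite{JM}. In the theory of automorphic forms it is called a Hecke modification. For a curve over a finite field, the sum over all subspaces is a \emph{Hecke operator}, and the Langlands correspondence describes the joint spectrum of these operators.

For a curve over a local field the sum has to be replaced by an integral, and functions by half-densities. Such operators were considered by A.~Braverman and D.~Kazhdan \cite{BK1} and by M.~Kontsevich \cite{Kon}. They are the basis of the \emph{analytic Langlands correspondence} of P.~Etingof, E.~Frenkel, and D.~Kazhdan \cite{EFK1,EFK2,EFK3}. Over the complex numbers this correspondence predicts, in agreement with a proposal of J.~Teschner \cite{Tes}, a discrete joint spectrum labelled by opers with real monodromy. Its analytic foundation is the \emph{compactness conjecture} of \cite{EFK1}: the Hecke operators extend to commuting compact normal operators on the Hilbert space of half-densities, the adjoint of each of them is the operator of the opposite type, and their common kernel is zero.

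The difficulty is that a modification of a stable bundle need not be stable, so that even the convergence of the integrals is not clear. In \cite{EFK2} the conjecture was proved for $PGL_2$ on the sphere with parabolic points. That proof uses explicit formulas, which exist because a general bundle of even degree on the sphere is projectively trivial. To our knowledge, the conjecture has remained open in higher rank and in higher genus.

Braverman and Kazhdan \cite{BK2} suggested working with \emph{Schwartz half-densities} on the whole stack of bundles. The Hecke operators preserve this class, and they conjectured that its elements give square-integrable half-densities on the moduli space. In rank two, A.~Braverman, D.~Kazhdan, and A.~Polishchuk \cite{BKP} proved that the relevant integrals converge at very stable bundles. Kazhdan and Polishchuk \cite{KP} proved square-integrability for $PGL_2$ on the sphere over non-archimedean fields.

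We prove both conjectures over $\CC$ for $PGL_m$, in any genus and with any admissible number of parabolic points. The modifications that we use resemble the \emph{elementary} Schlesinger transformations treated by A.~Dzhamay, H.~Sakai, and T.~Takenawa \cite{DST}. They write the multiplier in terms of two complementary projectors. Such a multiplier moves the two off-diagonal blocks of a matrix in opposite directions, and, when the projectors are adapted to the residues, it keeps a logarithmic connection logarithmic. Multipliers of this form appear in our proof in three ways.

First, we let the multiplier depend on the parameter of a degenerating family instead of the point of the curve. Two limits of the same family are joined by a chain of elementary transformations, and logarithmic vector fields on the base can be carried along this chain. This bounds the poles of the product of two Schwartz half-densities and gives square-integrability, see Theorem~\ref{thm:L2}. Modifications along the special fibre are familiar from the work of S.~Langton \cite{Lan}.

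Next, we take a constant multiplier. It contracts a neighborhood of a very unstable bundle, and as a result one half-density dominates all Schwartz half-densities, see Theorem~\ref{thm:tight}. Boundedness of the Hecke operators then follows from Schur's test. The contraction itself is due to V.~Drinfeld and D.~Gaitsgory \cite{DG}, and a related boundedness statement in rank two over non-archimedean fields appears in \cite{BKP}.

Finally, we return to transformations at a point of the curve and show that a long chain of them moves a bundle in all directions. This gives compactness, see Theorem~\ref{thm:compact}. The absence of a common kernel, Theorem~\ref{thm:kernel}, comes from letting $m$ elementary transformations collide and applying the limit formula of Harish-Chandra.

Section~\ref{sec:prelim} contains the definitions. Degenerating families are studied in Section~\ref{sec:degen}, and the compactness conjecture is proved in Sections~\ref{sec:compact} and~\ref{sec:kernel}. Section~\ref{sec:examples} has two examples on the sphere, and in the last section we say what remains open.

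\section{Preliminaries}\label{sec:prelim}

\subsection{Parabolic Bundles}
Let $X$ be a connected smooth projective complex curve of genus $g$, let $S=\{z_1,\dots,z_n\}\subset X$, and let $m\geq2$. By a \emph{bundle} we mean a vector bundle $E$ of rank $m$ with a complete flag in each fibre $E_{z_i}$. Let $\B$ be the stack of $PGL_m$-bundles with Borel reductions at $S$. Its points are bundles up to a twist by a line bundle.

We write $\ad E$ for the sheaf of traceless endomorphisms \emph{preserving the flags}. The stack $\B$ is smooth with affine diagonal. Its tangent complex at $E$ is $R\Gamma(X,\ad E)[1]$, so its canonical bundle $K$ has the fibre $\det R\Gamma(X,\ad E)$. The dual of $H^1(\ad E)$ is the space of \emph{Higgs fields}. These are traceless $\operatorname{End}E$-valued one-forms, regular outside $S$, with simple poles at $S$ whose residues are nilpotent with respect to the flags.

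\begin{assumption}\label{as:hyp}
Throughout the paper $\kappa:=2g-2+n>0$.
\end{assumption}

This is the setting of \cite{EFK1}. A general point of $\B$ then has no automorphisms, and we fix a dense open substack $M\subset\B$ that is a smooth variety. Varieties are allowed to be disconnected.

\subsection{Half-Densities and Charts}
For a holomorphic line bundle $L$, let $|L|$ be the line bundle whose transition functions are the absolute values of those of $L$. Densities on a complex manifold $U$ are sections of $|K_U|^2$. Our Hilbert space is
\[
\HH=L^2(M,|K|).
\]
It does not depend on the choice of $M$. Relations between half-densities on $M$ are understood almost everywhere.

A \emph{chart} is a smooth morphism $p:U\to\B$ from a variety. We put
\[
\Lambda_U=|K_{U/\B}|^2\otimes p^*|K|=|K_U|^2\otimes p^*|K|^{-1}.
\]
A Borel section $f$ of $\Lambda_U$ can be integrated over the fibres $p^{-1}(E)$, $E\in M$, if it is non-negative or if the integrals converge absolutely. The result is a half-density $p_*f$ on $M$. For smooth $f$ with compact support we get the \emph{Schwartz half-densities} of \cite{BK2}. The fibres are not closed in $U$, so convergence is not automatic even in this case.

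\begin{lemma}\label{lem:transfer}
Let $p:U\to\B$ and $p':U'\to\B$ be charts, and let $\pi,\pi'$ be the projections of $W=U\times_\B U'$. Let $C\subset U$ be compact and $O\subset U'$ be open in the classical topology, with $p(C)\subset p'(O)$. Then there is a smooth section $\rho\geq0$ of $|K_{W/U}|^2$, with compact support in $\pi'^{-1}(O)$, such that $\pi_*\rho=1$ on $C$. For bounded $f$ vanishing outside $C$, the \emph{transfer}
\[
f'=\pi'_*(\rho\,\pi^*f)
\]
is a section of $\Lambda_{U'}$ vanishing outside $\pi'(\supp\rho)$, and $\sup|f'|\leq \mathrm{const}\cdot\sup|f|$. If $f\geq0$ or $p_*|f|<\infty$, then $p'_*f'=p_*f$.
\end{lemma}

\begin{proof}
Both projections are submersions, and each point of $C$ has a preimage in $\pi'^{-1}(O)$. Take a finite sum of bump densities whose fibre integral is positive near $C$, and normalize it. The rest is Fubini's theorem.
\end{proof}

\subsection{Elementary Divisors}
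Let $\bP$ be a projector and let $\bQ=\mathbf{I}-\bP$. We consider the multiplier
\[
\bR(\tau)=\bQ+\tau\bP .
\]
For $\bP$ of rank one and $\tau=(z-\zeta_0)/(z-z_0)$ this is the elementary divisor of \cite{DST}. For any matrix $\bA$ and constant $\bP$,
\begin{equation}\label{eq:blocks}
\bR\bA\bR^{-1}=\bQ\bA\bQ+\bP\bA\bP+\tau\,\bP\bA\bQ+\tau^{-1}\bQ\bA\bP,\qquad
\bR^{-1}d\bR=\bP\,\frac{d\tau}{\tau}.
\end{equation}

We call a decomposition $E=E_{\bQ}\oplus E_{\bP}$ a \emph{splitting} if each member of each flag is the sum of its intersections with the two summands. Then $\ad E=\ad_0\oplus\ad_-\oplus\ad_+$, where $\ad_0$ is block-diagonal, $\ad_-\subset\mathcal{H}om(E_{\bQ},E_{\bP})$, and $\ad_+\subset\mathcal{H}om(E_{\bP},E_{\bQ})$.

\begin{lemma}\label{lem:RR}
For a splitting with $\operatorname{rank}E_{\bP}=r$, defined over any extension field of $\CC$,
\[
\chi(\ad_+)+\chi(\ad_-)=-\kappa\,r(m-r).
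\]
\end{lemma}

\begin{proof}
The two sheaves $\mathcal{H}om$ are dual, so the sum of their Euler characteristics is $(2-2g)r(m-r)$. At each $z_i$ choose a basis adapted to the flag and to the splitting. Of two transposed off-diagonal matrix units exactly one preserves the flag, so $z_i$ imposes $r(m-r)$ conditions in total.
\end{proof}

\subsection{Hecke Operators}
Fix $x\in X\setminus S$, a local coordinate $z$ centered at $x$, and $1\leq r\leq m-1$. For a subspace $V\subset E_x$ of codimension $r$, let $E'\subset E$ be the sheaf of sections whose value at $x$ lies in $V$. In a local frame with $V=\operatorname{Im}\bQ$ we have $E'=\bR(z)E$. Let $Z$ be the stack of such pairs $E\supset E'$. Both projections $q,q':Z\to\B$, to $E$ and to $E'$, are Grassmannian bundles.

Put $\fq=\ad E\cap\ad E'$. By (\ref{eq:blocks}), the tangent spaces to the fibres of $q$ and $q'$ are
\[
\ad E/\fq=\Hom(V,E_x/V),\qquad \ad E'/\fq=z^{-1}\Hom(E_x/V,V).
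\]
They are dual to each other. Since $K_Z=K_q\otimes q^*K=K_{q'}\otimes q'^*K$, where $K_q$ and $K_{q'}$ are the relative canonical bundles, we obtain
\begin{equation}\label{eq:iso}
K_Z^{2}\simeq q^*K\otimes q'^*K,\qquad\text{or equivalently}\qquad K_q^{2}\simeq q'^*K\otimes q^*K^{-1}.
\end{equation}
Thus the pull-back of a half-density by $q'$ can be integrated over the fibres of $q$. The \emph{Hecke operator} is
\[
H_r(x)\psi=q_*q'^*\psi .
\]
At this stage it is defined for non-negative $\psi$, with infinite values allowed. A change of the coordinate $z$ multiplies it by a positive constant.

\begin{remark}\label{rem:lambda}
These are the operators of \cite{EFK1} for the fundamental coweights of $PGL_m$. The operator for any other dominant coweight is a product of the $H_r(x)$, see \cite{EFK1,EFK3}, so it is enough to study the latter.
\end{remark}

For a word $w=(x_1,r_1;\dots;x_l,r_l)$, let $Z_w$ be the stack of chains $E_0\supset\dots\supset E_l$ with steps of these types, and let $q,q'$ be its projections to $E_0$ and $E_l$. Multiplying the second isomorphisms in (\ref{eq:iso}) for the separate steps, we get (\ref{eq:iso}) for $Z_w$. Then $H_w:=H_{r_1}(x_1)\cdots H_{r_l}(x_l)=q_*q'^*$. The following properties are well known, see \cite{EFK1,BK2}.

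\begin{lemma}\label{lem:formal}
For non-negative half-densities and sections the following holds.
\begin{enumerate}[(i)]
\item $\int_M\varphi\,H_r(x)\psi=\int_M\psi\,H_{m-r}(x)\varphi$.
\item If $x\neq y$, the words $(x,r;y,s)$ and $(y,s;x,r)$ give the same stack and, up to sign, the same isomorphism (\ref{eq:iso}). Hence $H_r(x)$ and $H_s(y)$ commute.
\item Let $p:U\to\B$ be a chart and $U_w=Z_w\times_{q',\B}U$. Then $q$ induces a chart $p_w:U_w\to\B$, the projection $u:U_w\to U$ is proper, $u^*\Lambda_U\simeq\Lambda_{U_w}$, and $H_w(p_*f)=(p_w)_*(u^*f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (i) equal $\int_Zq^*\varphi\,q'^*\psi$, because $(E\supset E')\mapsto(E'\supset E(-x))$ exchanges $q$ with $q'$ and $r$ with $m-r$. In (ii), both stacks classify a subspace of $E_x$ together with a subspace of $E_y$, and both isomorphisms come from the direct sum of the dualities at $x$ and $y$. Part (iii) follows from (\ref{eq:iso}) and Fubini's theorem, since $q$ and $q'$ are smooth and proper.
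\end{proof}

\section{Schlesinger Transformations in Degenerating Families}\label{sec:degen}

Let $R\supset\CC$ be a discrete valuation ring with uniformizer $t$, fraction field $F$, and residue field $k$. The scheme $X_R$ is a regular surface, and we denote by $\eta$ the generic point of its special fibre $X_k$.

A \emph{lattice} in a vector bundle on $X_F$ is a torsion-free coherent extension $\fa$ of it to $X_R$. It determines a free $R$-submodule $D(\fa)=\det R\Gamma(X_R,\fa)$ in the determinant of cohomology of that bundle. For two lattices in the same bundle,
\begin{equation}\label{eq:index}
D(\mathfrak{b})=t^{-[\mathfrak{b}:\fa]}D(\fa),\qquad\text{where}\quad
[\mathfrak{b}:\fa]=\chi\big(\mathfrak{b}/(\fa\cap\mathfrak{b})\big)-\chi\big(\fa/(\fa\cap\mathfrak{b})\big)
\end{equation}
and $\chi$ is computed with lengths over $R$. The flags of a bundle on $X_F$ extend uniquely to any locally free lattice in it.

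We begin by factoring the passage from one lattice to another into elementary transformations.

\begin{lemma}\label{lem:chain}
Let $\E,\E'$ be locally free lattices in a bundle $E$ on $X_F$, and suppose that $\E'\neq t^j\E$ for all $j$. After multiplying $\E'$ by a power of $t$, we can find locally free lattices $\E=\E_0\supset\dots\supset\E_l=\E'$, $l\geq1$, with the following properties. Put $\fa_i=\ad\E_i$ and $\fq_i=\fa_{i-1}\cap\fa_i$.
\begin{enumerate}[(i)]
\item Locally on $X_R$ there is a frame of $\E_{i-1}$, adapted to the flags, in which $\E_i=\bR(t)\E_{i-1}$ with a diagonal projector $\bP$ of rank $r_i$, $1\leq r_i\leq m-1$.
\item The sheaves $\fa_{i-1}/\fq_i$ and $\fa_i/\fq_i$ are vector bundles of the same rank on $X_k$. Their Euler characteristics $\chi_i^-$ and $\chi_i^+$ satisfy $\chi_i^-+\chi_i^+=-\kappa\,r_i(m-r_i)$.
\item The map $\bigoplus_{i=0}^l\fa_i\to\bigoplus_{i=1}^l(\fa_{i-1}+\fa_i)$, $(s_i)\mapsto(s_i-s_{i-1})$, is surjective at $\eta$.
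\end{enumerate}
\end{lemma}

\begin{proof}
A locally free lattice is determined by its stalk at $\eta$. Choose a basis $e_a$ of $\E_\eta$ such that $t^{\lambda_a}e_a$ is a basis of $\E'_\eta$. We may assume that $\min\lambda_a=0$, and then $l=\max\lambda_a\geq1$. Put $\E_i=\E\cap t^{i-l}\E'$. This sheaf is reflexive, hence locally free. Its stalk at $\eta$ has the basis $t^{\lambda_a(i)}e_a$, where $\lambda_a(i)=\max(0,\lambda_a+i-l)$.

We have $t\E_{i-1}\subset\E_i$. The quotient $E_{\bP}=\E_{i-1}/\E_i$ has projective dimension one on $X_R$, so it is a vector bundle on $X_k$. Its rank is $r_i=\#\{a:\lambda_a>l-i\}$, which lies between $1$ and $m-1$. Hence $E_{\bQ}=\E_i/t\E_{i-1}$ is a subbundle of $\E_{i-1}|_{X_k}$, and this proves (i) away from $S$.

At the closed point over $z_j$ choose a basis adapted both to the flag and to $E_{\bQ}$. Extend each basis vector along $z_j\times\operatorname{Spec}R$ inside its member of the flag. Extend it also along $X_k$, inside $E_{\bQ}$ if it lies there. The two curves are transversal, so these extensions come from one local section of $\E_{i-1}$. This completes the proof of (i).

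In these frames (\ref{eq:blocks}) identifies $\fa_{i-1}/\fq_i$ and $\fa_i/\fq_i$ with the sheaves $\ad_-$ and $\ad_+$ of $E_{\bQ}\oplus E_{\bP}$ with its induced flags. So (ii) is Lemma~\ref{lem:RR}.

We check (iii) for each matrix entry separately, treating the traceless diagonal part as one constant entry. The difference $\lambda_a(i)-\lambda_b(i)$ is monotone in $i$, so the corresponding entries of the $\fa_i$ form a monotone sequence of modules. If it increases, we solve for the $s_i$ successively, starting from $s_0=0$. If it decreases, we start from $s_l=0$.
\end{proof}

To apply the lemma we need convenient charts. Let $\Delta$ be an effective divisor disjoint from $S$. The stack $\B_\Delta$ of points of $\B$ with a trivialization along $\Delta$ is smooth over $\B$, and its tangent complex is $R\Gamma(\ad E(-\Delta))[1]$. A \emph{$\Delta$-chart} is an affine variety $U$, \'etale over $\B_\Delta$, such that $H^0(\ad E(-\Delta))=0$ on $U$, the family comes from a vector bundle on $X\times U$, and $K_U^2\otimes p^*K^{-1}$ has a generator $\sigma$. A given point of $\B$ is covered by a $\Delta$-chart whenever $\Delta$ is a large multiple of a point of $X\setminus S$.

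Let $U$ be a $\Delta$-chart and $U'$ be a $\Delta'$-chart, where $\Delta$ and $\Delta'$ are \emph{disjoint}, and let $W=U\times_\B U'$. The Kodaira--Spencer map identifies $TW$ with $H^1(\ad E(-\Delta-\Delta'))$. The isomorphism $K_W\simeq K_U\otimes K_{U'}\otimes K^{-1}$ comes from the exact sequence
\begin{equation}\label{eq:MV}
0\to\ad E(-\Delta-\Delta')\to\ad E(-\Delta)\oplus\ad E(-\Delta')\to\ad E\to0 .
\end{equation}
Thus $\omega=\sigma\sigma'$ is a generator of $K_W^2$. By the theorems of Nagata and Hironaka, $W$ is the complement of a simple normal crossing divisor in a smooth variety $\overline W$ that is proper over $U\times U'$.

\begin{theorem}\label{thm:order}
The order of $\omega$ along each component $\Gamma$ of $\overline W\setminus W$ is at least $\kappa(m-1)-2$.
\end{theorem}

\begin{proof}
Let $R$ be the local ring of $\Gamma$. The maps from $\operatorname{Spec}R$ to $U$ and $U'$ give vector bundles $\E$ and $\E'$ on $X_R$, which are identified over $X_F$ up to a line bundle. This line bundle extends to $X_R$, so we may regard $\E$ and $\E'$ as lattices in one bundle $E$. If $\E'=t^j\E$, then the isomorphism of the projective bundles extends over $R$, and $\operatorname{Spec}R$ maps to $W$. This is impossible, because $\overline W$ is separated and $\Gamma$ lies in the boundary. So Lemma~\ref{lem:chain} applies. Consider the complex
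\[
\mathcal{C}=\Big[\fa_0(-\Delta)\oplus\fa_1\oplus\dots\oplus\fa_{l-1}\oplus\fa_l(-\Delta')\longrightarrow\bigoplus_{i=1}^l(\fa_{i-1}+\fa_i)\Big]
\]
in degrees $0$ and $1$, with the differential from part (iii). Over $X_F$ it is quasi-isomorphic to $\ad E(-\Delta-\Delta')$, so $D(\mathcal{C})=\det R\Gamma(\mathcal{C})$ is an $R$-submodule of $K_W\otimes F$. We compare it first with $\omega$ and then with the logarithmic forms.

Put $D_0=D(\fa_0(-\Delta-\Delta'))$. By part (ii), the index $[\fa_l:\fa_0]=\sum(\chi_i^+-\chi_i^-)$ does not change when both lattices are twisted by $-\Delta'$. The section $\omega$ generates
\[
D(\fa_0(-\Delta))^2\,D(\fa_0)^{-1}\,D(\fa_l(-\Delta'))^2\,D(\fa_l)^{-1}.
\]
If we replace $\fa_l$ by $\fa_0$ here, we get $D_0^2$, by the sequence (\ref{eq:MV}) for $\fa_0$. Hence (\ref{eq:index}) gives $R\omega=t^{-\sum(\chi_i^+-\chi_i^-)}D_0^2$. Similarly, if we replace all $\fa_i$ by $\fa_0$ in $\mathcal{C}$, its determinant becomes $D_0$. Since $[\fa_{i-1}+\fa_i:\fa_i]=\chi_i^-$, we get $D(\mathcal{C})=t^{\sum\chi_i^-}D_0$. Therefore
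\begin{equation}\label{eq:gain}
R\omega=t^{e}D(\mathcal{C})^2,\qquad e=-\sum_i(\chi_i^++\chi_i^-)=\kappa\sum_ir_i(m-r_i)\geq\kappa(m-1).
\end{equation}

The module $\mathbb{H}^0(\mathcal{C})$ is torsion-free and vanishes over $F$, so it is zero. By part (iii), the cokernel of the differential of $\mathcal{C}$ has finite support. The fibres of $X_R$ are curves, so $\mathbb{H}^j(\mathcal{C})=0$ for $j\geq2$. Thus $D(\mathcal{C})=(\det N)^{-1}$, where $N=\mathbb{H}^1(\mathcal{C})$ and $N\otimes F=TW\otimes F$.

Let $L$ be the stalk of $T_{\overline W}(-\log\Gamma)$ at $\Gamma$. We claim that each $\delta\in L$ lifts to $N$. Here $\delta$ is a derivation of $R$ with $\delta t\in tR$, and we extend it to $X_R$ by zero on $\mathcal{O}_X$. Local connections on $\E_i$ along $\delta$ that preserve the flags, taken modulo scalars, form a torsor under $\fa_i$. The connection that annihilates the frame of $\E_{i-1}$ from part (i) has, by (\ref{eq:blocks}), the matrix $\bP\,\delta t/t$ in the corresponding frame of $\E_i$. This matrix is regular and diagonal. So the torsors for $\E_{i-1}$ and $\E_i$ locally have a common section, and any two of their local sections differ by a section of $\fa_{i-1}+\fa_i$.

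Choose such connections $\nabla_i^\alpha$ on the members of an affine cover, with $\nabla_0^\alpha$ preserving the trivialization along $\Delta$ and $\nabla_l^\alpha$ preserving the one along $\Delta'$. Then
\[
\big((\nabla_i^\alpha-\nabla_i^\beta)_i,\ (\nabla_i^\alpha-\nabla_{i-1}^\alpha)_i\big)
\]
is a one-cocycle of $\mathcal{C}$, and its class does not depend on the choices. Over $X_F$ we may take the $\nabla_i^\alpha$ independent of $i$, because $\Delta$ and $\Delta'$ are disjoint. We then recognize the Kodaira--Spencer class of $\delta$, and the claim is proved.

Lifting a basis, we get an injection $L\to N$ whose cokernel has finite length. Hence $\det L\subset\det N$, that is, $D(\mathcal{C})$ is contained in the stalk of $K_{\overline W}(\Gamma)$. By (\ref{eq:gain}), the order of $\omega$ as a section of $K_{\overline W}^2$ is at least $e-2$.
\end{proof}

We can now prove the conjecture of Braverman and Kazhdan in our setting.

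\begin{theorem}\label{thm:L2}
Let $p:U\to\B$ be any chart and let $C\subset U$ be compact. For a bounded Borel section $f$ of $\Lambda_U$ vanishing outside $C$, the integral $p_*f$ converges absolutely almost everywhere, and
\[
\|p_*f\|_{\HH}\leq\mathrm{const}\cdot\sup|f|.
\]
In particular, all Schwartz half-densities belong to $\HH$.
\end{theorem}

\begin{proof}
It is enough to show that $p_*f\in\HH$ for each bounded $f\geq0$ with compact support. Cut the support into small pieces and apply Lemma~\ref{lem:transfer}. Then $p_*f$ becomes a finite sum of half-densities of the same kind coming from $\Delta$-charts, where all $\Delta$ are multiples of one point. Do the same with $\Delta'$-charts for another point. By Fubini's theorem, $\int_M(p_*f)^2$ is bounded by a finite linear combination of integrals of $|\omega|$ over the preimages of compact subsets of products of two such charts. These preimages are relatively compact in $\overline W$. By Theorem~\ref{thm:order} and Assumption~\ref{as:hyp}, $\omega$ has at most simple poles along a normal crossing divisor. The function $|t|^{-1}$ is locally integrable on $\CC$, so the integrals are finite.
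\end{proof}

\section{Boundedness and Compactness}\label{sec:compact}

\subsection{A Dominating Half-Density}
Consider the bundles for which consecutive Harder--Narasimhan slopes of the underlying vector bundle differ by at most $\kappa$. Up to twists, they form a bounded family. Fix a quasi-compact open substack $\B_0\subset\B$ that contains this family and $M$.

By boundedness, each point of $\B_0$ is represented by a bundle $E$ with globally generated dual and with degree in a fixed finite set. General sections of the dual embed $E$ in $\mathcal{O}_X^m$. So $\B_0$ lies in the image of a \emph{projective} scheme, namely a finite union of flag bundles over Quot schemes of torsion quotients of $\mathcal{O}_X^m$. This scheme lifts locally to charts. By compactness, there are a chart $p_0:U_0\to\B$ and a smooth compactly supported section $\xi\geq0$ of $\Lambda_{U_0}$ such that the image of $O_0=\{\xi>0\}$ contains $\B_0$. We put
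\[
\Xi=(p_0)_*\xi .
\]
This half-density is positive on $M$, and $\Xi\in\HH$ by Theorem~\ref{thm:L2}.

\begin{theorem}\label{thm:tight}
Let $p:U\to\B$ be any chart, $C\subset U$ be compact, and $f$ be a positive continuous section of $\Lambda_U$. Then
\begin{enumerate}[(i)]
\item for each $\varepsilon>0$ there is a compact set $C_\varepsilon\subset p^{-1}(\B_0)$ such that $p_*(f1_{C\setminus C_\varepsilon})\leq\varepsilon\,\Xi$;
\item $p_*(f1_C)\leq\mathrm{const}\cdot\Xi$.
\end{enumerate}
\end{theorem}

\begin{proof}
Call $C$ \emph{tight} if (i) holds. This does not depend on $f$, and finite unions of tight sets are tight. A tight set satisfies (ii), because the transfer of $f1_{C_\varepsilon}$ to $O_0$ is bounded by a multiple of $\xi$.

Suppose that $C'$ is a tight set in another chart and that the image of its interior contains $p(C)$. Take $\rho$ from Lemma~\ref{lem:transfer} and put $C_\varepsilon=\pi(\supp\rho\cap\pi'^{-1}(C'_\varepsilon))$. The transfer of $f1_{C\setminus C_\varepsilon}$ vanishes outside $C'\setminus C'_\varepsilon$ and is bounded independently of $\varepsilon$. So $C$ is tight. Call a point of $\B$ \emph{good} if it lies in the image of the interior of some tight set. It follows that a compact set lying over good points is tight, and it remains to show that each $E$ is good. We use induction on $h^0(\ad E)$.

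Points of $\B_0$ are clearly good. If $E\notin\B_0$, its Harder--Narasimhan filtration has a term $E_{\bQ}$, with quotient $E_{\bP}$ of some rank $r$, such that $\mu_{\min}(E_{\bQ})>\mu_{\max}(E_{\bP})+\kappa$. Give $E_{\bQ}\oplus E_{\bP}$ the induced flags. Then
\begin{equation}\label{eq:vanish}
H^0(\ad_-)=0,\qquad H^1(\ad_+)=0.
\end{equation}
The first equality is clear from the slopes. For the second, $\ad_+$ contains $\mathcal{H}om(E_{\bP},E_{\bQ})(-S)$ with finite colength, and $H^1$ of this sheaf is dual to $\Hom(E_{\bQ},E_{\bP}\otimes K_X(S))=0$. Local splittings of $E$ form a torsor under $\ad_+$, so $E=E_{\bQ}\oplus E_{\bP}$ is a splitting. In particular, $h^0(\ad E)>0$. Put $a=h^0(\ad_+)$ and $b=h^1(\ad_-)$. By Lemma~\ref{lem:RR},
\[
b-a=\kappa\,r(m-r)>0.
\]

Let $T$ be a smooth affine variety carrying a versal family of the two summands with their flags. Shrinking $T$, we may assume that (\ref{eq:vanish}) holds on $T$, that $h^0(\ad)$ does not exceed $h^0(\ad E)$, and that the spaces $H^1(\ad_-)$ form a trivial bundle. Represent a basis of this bundle by cocycles for a cover of $X$ by two affine sets. For $y\in T$ and $v\in\CC^b$, let $E_{y,v}$ be the direct sum reglued by $1+v$. We get a morphism $p:U=T\times\CC^b\to\B$.

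By (\ref{eq:blocks}), the constant multiplier $\bR(c)$ gives an isomorphism $E_{y,v}\simeq E_{y,cv}$ for $c\in\CC^*$. The morphism $p$ is smooth along $v=0$ by (\ref{eq:vanish}), and so, by scaling, it is a chart. Along $v=0$ the action on $\det TU$ has weight $b$. The action on $\det H^1(\ad)\otimes(\det H^0(\ad))^{-1}$ has weight $b+a$, since $\ad_-$ has weight $1$ and $\ad_+$ has weight $-1$. After shrinking $T$ again, a generator of $K_U^2\otimes p^*K^{-1}$ along $v=0$ extends to a section $\sigma$ with $c^*\sigma=c^{b-a}\sigma$. Its zero set is closed, invariant, and disjoint from $v=0$, hence empty.

Let $T_0\subset T$ be a compact neighborhood of the base point, and put $C_j=T_0\times\{2^{-j-1}\leq\|v\|\leq2^{-j}\}$. Scaling preserves the fibres of $p$, so
\begin{equation}\label{eq:shell}
p_*(|\sigma|1_{C_j})=2^{-j(b-a)}\,p_*(|\sigma|1_{C_0}).
\end{equation}

The sheaf $\ad E_{y,v}$ has a filtration with successive quotients $\ad_-$, $\ad_0$, $\ad_+$. The connecting map $H^0(\ad_0)\to H^1(\ad_-)$ sends the traceless part of $\bP$ to $\pm v$. So $h^0(\ad E_{y,v})<h^0(\ad E_{y,0})\leq h^0(\ad E)$ for $v\neq0$. By induction, every $C_j$ is tight, and the right side of (\ref{eq:shell}) is at most $\mathrm{const}\cdot2^{-j(b-a)}\Xi$. The set $v=0$ does not meet $p^{-1}(M)$, because its points have automorphisms. Using tightness for finitely many $C_j$ and summing the geometric series for the others, we see that $T_0\times\{\|v\|\leq1\}$ is tight. Thus $E$ is good.
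\end{proof}

\subsection{Long Chains of Elementary Transformations}
Fix $x$ and $r$, and let $w_l$ be the word $(x,r;x,m-r)$ repeated $l$ times. For a word $w$, denote by $Z_w(E)$ the variety of chains starting at $E$. It is a tower of Grassmannian bundles, so it is smooth and irreducible.

\begin{lemma}\label{lem:long}
There is $l\geq1$ such that, for every $E\in\B_0$, the morphism $q':Z_{w_l}(E)\to\B$ is smooth on a dense open subset.
\end{lemma}

\begin{proof}
Consider one step $E\supset E'$ and a Higgs field $\Phi$ on $E'$. Its pairing with a tangent vector $s\in\ad E/\fq$ to the Grassmannian is $\pm\operatorname{res}_x\operatorname{tr}(s\Phi)$. This vanishes for all $s$ if and only if $\Phi$ is also regular on $E$ at $x$. In that case $q^*\Phi=q'^*\Phi$, as both are the same functional on $H^1(\fq)$. By induction on the length, $q'|_{Z_w(E)}$ is smooth at a chain if and only if no non-zero Higgs field is regular at $x$ on all its members.

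Suppose that $\Phi\neq0$ is such a field, and that it vanishes at $x$ to order $o\geq0$ on the last member. Its leading coefficient is traceless and non-zero, so it fails to preserve some subspace $V$ of any prescribed codimension between $1$ and $m-1$. Make the next step along $V$. The matrix $\bR(z)^{-1}\Phi\bR(z)$ contains the block $z^{-1}\bP\Phi\bQ$, so it has order exactly $o-1$. After $o+1$ such steps $\Phi$ has a pole. The space of Higgs fields is finite-dimensional, so each $E$ starts a chain of some type $w_l$ at which $q'$ is smooth, and all continuations of this chain have the same property.

For fixed $l$, the points $E$ that start such a chain form an open substack of $\B$. These substacks increase with $l$ and cover $\B$, so one of them contains $\B_0$.
\end{proof}

\begin{theorem}\label{thm:compact}
Let $x\in X\setminus S$ and $1\leq r\leq m-1$. Then
\begin{enumerate}[(i)]
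\item $H_r(x)$ is a bounded operator on $\HH$, and its adjoint is $H_{m-r}(x)$;
\item all these operators commute, and in particular they are normal;
\item $H_r(x)$ is compact.
\end{enumerate}
\end{theorem}

\begin{proof}
The measure $\mu=\Xi^2$ on $M$ is finite, and $h\mapsto h\Xi$ identifies $L^2(\mu)$ with $\HH$. For a word $w$, put $A_wh=\Xi^{-1}H_w(h\Xi)$. By Lemma~\ref{lem:formal}(iii) and Theorem~\ref{thm:tight}(ii), $H_w\Xi\leq\mathrm{const}\cdot\Xi$. So $A_w$ is bounded on $L^\infty(\mu)$. The same bound for the opposite word and Lemma~\ref{lem:formal}(i) show that it is bounded on $L^1(\mu)$. By the Riesz--Thorin theorem it is bounded on $L^2(\mu)$, and (i) follows.

Operators at different points commute by Lemma~\ref{lem:formal}(ii). Let $\varphi$ be smooth with compact support in $M$, and let $y$ vary in a small closed coordinate disc around $x$. The charts $M_{(y,s)}$ from Lemma~\ref{lem:formal}(iii) form a family that is smooth over the product of $\B$ and the disc. Choose $\rho$ in Lemma~\ref{lem:transfer} on the total space of this family. We get $H_s(y)\varphi=p'_*f_y$, where $f_y$ has support in a fixed compact set and is jointly continuous. By Theorem~\ref{thm:L2}, $H_s(y)\varphi\in\HH$ is continuous in $y$. For two such half-densities we can therefore let $y\to x$ in
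\[
\langle H_s(y)\varphi,H_{m-r}(x)\psi\rangle=\langle H_r(x)\varphi,H_{m-s}(y)\psi\rangle .
\]
This proves (ii).

For (iii), take $w=w_l$ from Lemma~\ref{lem:long}. Since $H_w=(H_r(x)H_r(x)^*)^l$, it is enough to show that $A_w$ is compact. Let $h$ be a bounded Borel function on $M$. We also write $h$ for its pull-back to $U_0$, extended by zero outside $p_0^{-1}(M)$. Applying Lemma~\ref{lem:formal}(iii) to the chart $U_0$, we have
\[
H_w(h\Xi)=(p_w)_*u^*(h\xi).
\]
Fix $\varepsilon>0$. By Theorem~\ref{thm:tight}(i), there is a continuous function $0\leq\alpha\leq1$ on $(U_0)_w$, with compact support over $\B_0$, such that
\begin{equation}\label{eq:small1}
(p_w)_*\big((1-\alpha)u^*\xi\big)\leq\varepsilon\,\Xi .
\end{equation}

We transfer the remaining part to $O_0$. Let $W=(U_0)_w\times_\B U_0$. It has two maps $\pi',u:W\to U_0$, which lie over the first and the last member of the chain respectively. With $\theta=\rho\,\alpha\,u^*\xi$, Lemma~\ref{lem:transfer} gives
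\[
(p_w)_*\big(\alpha\,u^*(h\xi)\big)=(p_0)_*\pi'_*(\theta\,u^*h).
\]

Let $W^\circ\subset u^{-1}(O_0)$ be the open set where $(\pi',u):W\to U_0\times U_0$ is a submersion. The restriction of $u$ to a fibre of $\pi'$ lying over $E$ is the base change of $q':Z_w(E)\to\B$ by $p_0$. Hence, by Lemma~\ref{lem:long}, on \emph{every} fibre of $\pi'$ the density $\theta$ vanishes almost everywhere outside $W^\circ$. Let $\beta$ run through an increasing sequence of continuous functions $0\leq\beta\leq1$, with compact supports in $W^\circ$, that tends to $1$ on $W^\circ$. The sections $\pi'_*((1-\beta)\theta)$ are continuous, vanish outside a fixed compact subset of $O_0$, and decrease to zero at each point. By Dini's theorem we can choose $\beta$ so that
\begin{equation}\label{eq:small2}
\pi'_*\big((1-\beta)\theta\big)\leq\varepsilon\,\xi .
\end{equation}

Now put
\[
A'h=\Xi^{-1}(p_0)_*\pi'_*(\beta\theta\,u^*h),\qquad A''=A_w-A'.
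\]
Both operators preserve positivity, so their norms on $L^1(\mu)$ do not exceed that of $A_w$. By (\ref{eq:small1}) and (\ref{eq:small2}), the norm of $A''$ on $L^\infty(\mu)$ is at most $2\varepsilon$. So its norm on $L^2(\mu)$ is $O(\sqrt\varepsilon)$.

Since $(\pi',u)$ is a submersion on $\supp\beta$, the map $h\mapsto\pi'_*(\beta\theta\,u^*h)$ is an integral operator whose kernel is continuous and has compact support in $O_0\times O_0$. The section $p_0^*\Xi$ is the restriction to $p_0^{-1}(M)$ of the fibre integral of $\xi$ along $U_0\times_\B U_0\to U_0$. This integral is lower semicontinuous and positive on $O_0$, so it is bounded below on compact subsets of $O_0$. Thus the kernel is bounded by a multiple of $\xi\boxtimes(\xi\,p_0^*\Xi)$, and
\[
|A'h|\leq\mathrm{const}\int_{U_0}|h|\,\xi\,p_0^*\Xi=\mathrm{const}\int_M|h|\,d\mu .
\]
A bounded operator from $L^1(\mu)$ to $L^\infty(\mu)$ has a bounded kernel, and $\mu$ is finite, so $A'$ is a Hilbert--Schmidt operator. Letting $\varepsilon\to0$, we see that $A_w$ is a norm limit of compact operators.
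\end{proof}

\section{The Common Kernel}\label{sec:kernel}

We need the limit formula of Harish-Chandra \cite{HC}, see also \cite{Var}, for the Lie algebra $\mathfrak{gl}_m(\CC)$. Let $s(\bA)\in\CC^m$ be the list of coefficients of the characteristic polynomial of $\bA$. For $G\in C_c^\infty(\mathfrak{gl}_m(\CC))$ and a diagonal matrix $\mathbf{x}$ with distinct entries $x_1,\dots,x_m$, put
\[
I_G(\mathbf{x})=\int_{s(\bA)=s(\mathbf{x})}G(\bA)\,\Big|\frac{d\bA}{ds}\Big|^2 .
\]
Up to a constant, this is the integral of $G(\mathbf{k}(\mathbf{x}+\mathbf{N})\mathbf{k}^{-1})$ over unitary $\mathbf{k}$ and strictly upper triangular $\mathbf{N}$. So it extends smoothly to all $\mathbf{x}$, and it depends smoothly on parameters. The limit formula states that
\begin{equation}\label{eq:HC}
(\mathcal{D}I_G)(0)=c_m\,G(0),\qquad
\mathcal{D}=\prod_{i<j}(\partial_{x_i}-\partial_{x_j})(\partial_{\bar x_i}-\partial_{\bar x_j}),\qquad c_m\neq0 .
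\end{equation}

\begin{theorem}\label{thm:kernel}
Let $\mathbb{D}\subset X\setminus S$ be any coordinate disc. The operators $H_1(x)$, $x\in\mathbb{D}$, have no common kernel. Consequently, $\HH$ is an orthogonal direct sum of finite-dimensional joint eigenspaces of all Hecke operators.
\end{theorem}

\begin{proof}
Let $z$ be the coordinate on $\mathbb{D}$ and $x_0$ be its center. Let $Y$ be the stack of pairs $E\supset E'$ such that $E/E'$ has length $m$ and is supported in $\mathbb{D}$, with projections $q,q'$ to $\B$. Choose a frame of $E$ over $\mathbb{D}$ and a basis of $H^0(E/E')$. Then $z$ acts by a matrix $\bA$ with spectrum in $\mathbb{D}$, and the frame maps to the columns of a matrix $\mathbf{B}$ that generate $\CC^m$ under $\bA$. So a fibre of $q$ is the quotient of this open set of pairs $(\bA,\mathbf{B})$ by a free action of $GL_m$, and $s(\bA)$ defines a map $s:Y\to\CC^m$.

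Let $Y^{\mathrm{cyc}}$ be the locus where $\bA$ has a cyclic vector. Its complement has codimension three, and $s$ is a submersion on it. At a point of $Y^{\mathrm{cyc}}$, each ordering $\mathbf{x}$ of the eigenvalues determines a unique chain from $E$ to $E'$ of type $w(\mathbf{x})=(x_1,1;\dots;x_m,1)$. So $Y^{\mathrm{cyc}}\times_{\CC^m}\mathbb{D}^m$ is an open part of the family of the stacks $Z_{w(\mathbf{x})}$. On this branched cover of $Y^{\mathrm{cyc}}$, the isomorphism (\ref{eq:iso}) and the form $ds$ give a trivialization of the pull-back of $K_Y^2\otimes q^*K^{-1}\otimes q'^*K^{-1}$. By Lemma~\ref{lem:formal}(ii), its square does not depend on the ordering. So the square descends to $Y^{\mathrm{cyc}}$, and by Hartogs' theorem it extends to $Y$ without zeros. We obtain a smooth isomorphism
\[
q'^*|K|\simeq|K_Y|^2\otimes q^*|K|^{-1}
\]
on all of $Y$. For distinct $x_i$, the value $H_{w(\mathbf{x})}\varphi(E)$ is the integral of $q'^*\varphi/|ds|^2$ over the set $s=s(\mathbf{x})$ in $q^{-1}(E)$.

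Fix a smooth half-density $\varphi\geq0$ with compact support in $M$, and let $h\in C^\infty(M)$. Multiply $q'^*(h\varphi)$ by a non-negative cut-off function of $s$ that has small support and equals $1$ near $0$. We get a smooth compactly supported section on $q'^{-1}(M)$, which is an open subset of a chart by means of $q$. Transfer it, by Lemma~\ref{lem:transfer}, to a disjoint union of small balls in a chart $p':U'\to\B$, over which the family has frames on $\mathbb{D}$. Then lift it to the pairs $(\bA,\mathbf{B})$, using a smooth compactly supported non-negative density of mass one on the $GL_m$-orbits, and integrate over $\mathbf{B}$. We make all these choices independently of $h$. The result is a smooth compactly supported $G_h(y,\bA)$, where $y\in U'$, such that
\begin{equation}\label{eq:orbital}
H_{w(\mathbf{x})}(h\varphi)=p'_*\big(y\mapsto I_{G_h(y,\cdot)}(\mathbf{x})\big)
\end{equation}
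for distinct $x_i$ close to $0$.

If $\bA=0$, then $E'=E(-x_0)$, which is the same point of $\B$ as $E$. Therefore $p'_*G_h(\cdot,0)=h\Theta$, where $\Theta=p'_*G_1(\cdot,0)$. The half-density $\Theta$ belongs to $\HH$. It is positive where $\varphi$ is positive and vanishes elsewhere.

Suppose that $H_1(x)\psi=0$ for all $x\in\mathbb{D}$. By normality $H_1(x)^*\psi=0$, so $\psi$ is orthogonal to (\ref{eq:orbital}). By Theorem~\ref{thm:L2}, the right side of (\ref{eq:orbital}) is a smooth function of $\mathbf{x}$ with values in $\HH$, and we may differentiate under $p'_*$. Now (\ref{eq:HC}) gives $\langle h\Theta,\psi\rangle=0$ for all $h$. So $\psi$ vanishes where $\varphi>0$, and since $\varphi$ is arbitrary, $\psi=0$.

The last statement is the spectral theorem for commuting compact normal operators without a common kernel.
\end{proof}

\section{Examples}\label{sec:examples}

On the sphere the general bundle of degree zero is trivial, and our constructions can be written in coordinates.

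\subsection{Rank Two with Three Points}
Let $g=0$, $n=3$, and $m=2$, so that $\kappa=1$. The even component of $M$ is a point. The trivial bundle with three lines $y_1,y_2,y_3$ gives a chart $U=(\mathbb{P}^1)^3$, and $p^{-1}(M)$ is the open $PGL_2$-orbit. The Haar form trivializes $K_{U/\B}$, so $\Lambda_U\simeq|K_U|$, and
\[
p_*\big(f\,|dy_1dy_2dy_3|\big)=\mathrm{const}\int\frac{f(y_1,y_2,y_3)\,|dy_1dy_2dy_3|^2}{|(y_1-y_2)(y_2-y_3)(y_3-y_1)|}.
\]
If the second chart in Theorem~\ref{thm:order} is the point itself, with $\Delta'=0$, then $\omega$ has a simple pole along each diagonal. So the bound $\kappa(m-1)-2=-1$ is attained.

\subsection{Averaging the Schlesinger Multiplier}
Let $g=0$, $n\geq3$, and let $m$ be arbitrary. A half-density on the component of the trivial bundle is a $PGL_m$-invariant half-density $\psi$ on the product of $n$ flag varieties. For distinct finite points $x,y\notin S$, a general chain of type $(y,1;x,m-1)$ leads again to a projectively trivial bundle. Its frame is formed by the columns of
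\[
\mathbf{I}+\frac{x-y}{z-x}\,\bP,\qquad \bP=\frac{\mathbf{f}\,\mathbf{g}^\dag}{\mathbf{g}^\dag\mathbf{f}},
\]
where $\mathbf{f}$ is a column and $\mathbf{g}^\dag$ is a row. This is the multiplier of \cite{DST}. Let $T_{\bP}$ be the map that acts on the $i$-th flag by the inverse of its value at $z_i$. Then
\[
H_1(y)H_{m-1}(x)\,\psi=c(x,y)\int T_{\bP}^*\psi\ |d\bP|^2,\qquad c(x,y)>0,
\]
where $d\bP$ is an invariant volume form on the variety of rank-one projectors. Indeed, $d\bP$ and the Jacobian of $T_{\bP}$ define an isomorphism as in (\ref{eq:iso}). It is unique up to a constant, because the product of this variety with the flag varieties has only constant invertible regular functions. The measure $|d\bP|^2$ has infinite mass, but by Theorem~\ref{thm:compact} the average is a compact operator.

\section{Conclusions}\label{sec:conclusions}

Theorems~\ref{thm:compact} and~\ref{thm:kernel}, together with Remark~\ref{rem:lambda}, establish the compactness conjecture of Etingof, Frenkel, and Kazhdan for $PGL_m$ over the complex numbers, on every curve with $2g-2+n>0$. In particular, the Hecke operators have a discrete joint spectrum with finite multiplicities. Theorem~\ref{thm:L2} proves, in the same generality, the square-integrability conjectured by Braverman and Kazhdan. Both convergence estimates rest on Lemma~\ref{lem:RR}: for half-densities, the degrees of the two blocks moved by an elementary Schlesinger transformation cancel, and only a positive multiple of $2g-2+n$ is left. We have not treated other simple groups or other local fields, and we have not addressed the conjectural bijection between the spectrum and the opers with real monodromy.

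\end{document}
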